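\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\A{\mathbb A}
\renewcommand\O{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\sB{\mathsf B}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\Fl{\operatorname{Fl}}
\newcommand\rk{\operatorname{rank}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}

\title{A virtual class for Cohen-Macaulay curves in 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every nonsingular projective 3-fold, we construct an integral,
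deformation invariant virtual class on Honsen's moduli space of
Cohen-Macaulay curves. The space has, in general, no perfect obstruction
theory of the expected dimension. The class arises instead as the main
term in a decomposition of the Pandharipande-Thomas virtual class of
stable pairs.

We evaluate the remaining terms. The two theories determine each other
by an explicit change of variables, already in the rational Chow groups
of the Chow variety. In classes which are primitive or of positive
anticanonical degree, the BPS state counts are the connected virtual
counts of Cohen-Macaulay curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

A compactification of the space of embedded curves in a nonsingular
projective 3-fold $X$ usually has many points lying over a single
nonsingular curve. Stable maps acquire contracted components, subschemes
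acquire points, and stable pairs acquire a divisor on the curve.
Honsen's space $H_n(X,\beta)$ has none of these extra points. It
parameterizes finite, generically embedding maps
$$f\colon C\to X,\qquad f_*[C]=\beta,\quad\chi(\O_C)=n,$$
from Cohen-Macaulay curves \cite{Hon}.

Pandharipande and Thomas \cite{PT} remarked that Honsen's space does not
seem to have a natural virtual class. They enlarged it to the space
$P_n(X,\beta)$ of stable pairs. Their main theorem provides a deformation
invariant virtual class on $P_n(X,\beta)$ of dimension
$$c=\int_\beta c_1(X).$$
We refine their theorem by constructing a class on the smaller space,
$$[H_n(X,\beta)]^{vir}\in A_c(H_n(X,\beta),\Z),$$
for all $X$, all $\beta\ne0$ and all $n$. It has the following properties.
\begin{enumerate}
\item[(i)] It is independent of all choices and deformation invariant.
On the open set of embedded curves, it agrees with the stable pairs
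class (Theorems \ref{class} and \ref{defo}).
\item[(ii)] A component of dimension $c$ whose general curve is a local
complete intersection is counted with its scheme theoretic multiplicity
(Theorem \ref{mult}).
\item[(iii)] The class $[P_n(X,\beta)]^{vir}$ is the sum of
$[H_n(X,\beta)]^{vir}$ and terms indexed by a number $k\ge1$ of removable
points. Removing the points takes the $k$th term to
$\binom{c-2(n-k)}{k}[H_{n-k}(X,\beta)]^{vir}$ (Theorem \ref{decomp}).
\end{enumerate}
Property (iii) holds with rational coefficients. Let $\rho$ denote the
map to the Chow variety of 1-cycles. Then (iii) yields
\begin{equation}\label{main}
\sum_n q^n\,\rho_*[P_n(X,\beta)]^{vir}
=\sum_n q^n(1+q)^{c-2n}\,\rho_*[H_n(X,\beta)]^{vir}.
\end{equation}
For $n=1-g$, the factor on the right is the contribution of an isolated
nonsingular curve of genus $g$ found in \cite[Section 4.2]{PT}. So that
formula holds virtually for all curves, however singular, nonreduced or
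obstructed.

The class cannot be obtained in the usual way. Already for $\PP^3$,
Honsen's space need not admit a perfect obstruction theory of virtual
dimension $c$ (Proposition \ref{nopot}).

Our construction separates two kinds of obstruction to deforming a
stable pair: those located at the zeros of the section, and the rest. We
remove the second kind by thickening the moduli space. On the thickening,
the pair is defined only near its zeros. The locus where there are no
zeros is then regular of the expected dimension. Its closure meets the
moduli space only in Honsen curves, and the refined intersection is the
virtual class.

\subsection*{Past work and future directions}
Taking the main component of an auxiliary space is the idea behind the
reduced Gromov-Witten invariants of Li, Vakil and Zinger; see \cite{VZ}
and, in higher genus, \cite{CMMP}. Enlarging the deformation space locally
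in order to count dimensions is in the spirit of Pardon's work
\cite{Par}. Our finite dimensional models for local deformations are
analogous to those of Grinberg, Kazhdan and Drinfeld for arcs \cite{Dr}.

Formula \eqref{main} has analogues in Gromov-Witten theory, due to
Ekholm and Shende for bare curves \cite{ES} and to Nesterov for
unramified maps \cite{Nes}. For irreducible classes on Calabi-Yau
3-folds, the BPS form of the stable pairs series is proven in \cite{PT3}.
For integral locally planar curves, Shende identified the coefficients of
the Euler characteristic series with multiplicities of Severi strata
\cite{Sh}. Cohen-Macaulay curves also occur in the proposal of Nekrasov
and Okounkov for membranes \cite{NO}. We know of no earlier construction
of a virtual class on Honsen's space.

The questions raised in \cite{PT} about branch maps and higher rank
pairs are not treated here.

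\section{Definitions}

\subsection{Pairs and curves}
We work over $\C$. A stable pair is a pure 1-dimensional sheaf $F$ on $X$
with a section $s$ whose cokernel $Q$ has finite support. The complex
$$I=\{\O_X\xrightarrow{s}F\}$$
is perfect of Tor-amplitude $[-1,1]$, and $h^1(I)=Q$. We write $P_n$ or
$P$ for the projective moduli space $P_n(X,\beta)$.

A \emph{Honsen curve} is a finite map $f\colon C\to X$ from a
Cohen-Macaulay curve, possibly disconnected or nonreduced, which is a
closed embedding over the complement of a finite set. The moduli space
$H=H_n=H_n(X,\beta)$ is a proper algebraic space \cite{Hon,Hei}. Taking
$F=f_*\O_C$, a Honsen curve is a stable pair together with an
$\O_X$-algebra structure on $F$ with unit $s$.

\begin{lem}\label{alg}
Let $R$ be a complete Noetherian local $\C$-algebra with residue field
$\C$, and let $\Lambda$ be a finite product of copies of
$R[[z_1,z_2,z_3]]$. Let $F$ be a finite $\Lambda$-module, flat over $R$,
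with pure 1-dimensional closed fiber. Let $s\in F$ have cokernel $Q$
finite over $R$.

There is a closed subscheme $Y\subset\Spec R$ such that $F\otimes_RR'$
has a $\Lambda\otimes_RR'$-algebra structure with unit $s$ if and only if
$\Spec R'$ maps to $Y$. The algebra structure is unique.
\end{lem}

\begin{proof}
By prime avoidance, the Fitting ideal of $Q$ contains an element $g$
which is regular on the closed fiber of $F$. Then $g$ is regular on $F$
after any base change, and $F/gF$ is finite and free over $R$. The module
$F[g^{-1}]$ is generated by $s$, so it is an algebra in exactly one way.
Any algebra structure on $F$ is the restriction of this one. Since
$gF\subset\Lambda s$, we have $F\cdot F\subset g^{-1}F$. Let $Y$ be the
zero scheme of the product map $F\otimes_\Lambda F\to g^{-1}F/F$.
\end{proof}

Hence $H\to P$ is a proper monomorphism, and so a closed embedding.

\subsection{Intersection theory}
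From now on, schemes are derived unless called classical. Cycles,
closures and dimensions always refer to the classical truncation.

By \cite[Theorem 2.7]{PT}, $P$ is the truncation of an open subscheme of
the derived stack of perfect complexes with trivialized determinant
\cite{STV}. We give $P$ this derived structure. The tangent complex is
$R\Hom(I,I)_0[1]$, so $P$ is quasi-smooth by \cite[Lemma 2.10]{PT}. The
resulting virtual class is that of \cite{PT}, since it depends only on the
scheme and the $K$-theory class of the obstruction theory \cite{Sie}.

We use Chow groups of schemes of finite type over adic completions of
finitely generated $\C$-algebras, as in \cite[Section 20.1]{Ful}. On an
open subset of such a scheme, cycles are graded by the dimension of their
closures. A quasi-smooth closed embedding $i\colon S\to T$ has cotangent
complex $E^\vee[1]$ for a vector bundle $E$, the normal bundle. Its Gysin
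map is
$$i^![V]=0_E^!\,[C_{V\cap S/V}].$$
Gysin maps are functorial and respect supports. They commute with proper
push-forward, Chern classes and flat pull-back, including pull-back to a
completion. If $S$ and $T$ are flat over a base, then $i^!$ preserves flat
pull-backs from that base. When $T$ is affine and complete along $S$, the
embedding is the zero locus of a section of a lift of $E$. These
statements are then the usual properties of localized Euler classes
\cite[Section 14.1]{Ful}; see also \cite{Man}.

An \emph{affine bundle} is a composite of torsors under vector bundles.
Pull-back along it is an isomorphism of Chow groups
\cite[Theorem 8.3]{Gil}. Every quasi-projective classical scheme has an
affine bundle whose total space is affine \cite{Jou}. As the total space is
affine, the smooth projection extends over any derived structure on the
base. We call the result a \emph{Jouanolou cover}.

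\subsection{Local complexes}\label{local}
Let $S$ be affine and almost of finite type over $\C$. A
\emph{neighborhood} of $S$ is a closed embedding $S\subset T$ in a
Noetherian affine scheme which is complete along $S$. We write $\O_T$ also
for its ring of functions. If the embedding is quasi-smooth, we call $T$ a
\emph{thickening} and denote the normal bundle by $E_T$.

A closed embedding $T_1\subset T_2$ of thickenings of $S$ is quasi-smooth.
Indeed, its cotangent complex along $S$ is the shifted kernel of the
surjection $E_{T_2}^\vee\to E_{T_1}^\vee$.

Now let $S\to P\times X^r$ be a family of pairs with marked points
$x_1,\dots,x_r$. Let
$$Z\subset X\times S$$
be the union of $\Supp Q$ and the graphs of the $x_i$. It is finite over
$S$. For a neighborhood $T$, the completion of $X\times T$ along $Z$ is an
affine formal scheme. Its ring $\Lambda_T$ is Noetherian and flat over
$\O_T$. Its formation commutes with restriction to closed subschemes of
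$T$.

\begin{defn}
A local complex on $T$ is a perfect complex $I_T$ over $\Lambda_T$
together with an identification of its restriction to $\Lambda_S$ with $I$.
\end{defn}

The module $Q_T=h^1(I_T)$ is finite over $\O_T$ by completeness. Let
$$T^\circ\subset T$$
be the complement of its support.

We will use two kinds of pushout along closed embeddings: $T_1\sqcup_ST_2$
for neighborhoods $T_i$ of $S$, and $S\sqcup_MU$ for a neighborhood $U$ of
a closed subscheme $M\subset S$. Both are neighborhoods of $S$. Local
complexes on the pieces glue, by \cite[Section 16.2]{Lur}.

\section{Charts and the virtual class}

\subsection{Two-term complexes}
Let $R$ be a classical Noetherian ring. We consider complexes of
$R$-modules with no cohomology above degree 1, and derived tensor
products. A map of such complexes is \emph{full} if it is bijective on
$H^1$ and surjective on $H^0$. Equivalently, its homotopy fiber has no
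cohomology above degree 0. Full maps are closed under composition and
homotopy pull-back.

For a complex $V=\{V^0\xrightarrow{d}V^1\}$ of finite free modules, let
$|V|$ be the derived zero locus of $d$ in the total space of $V^0$. Its
points over an $R$-algebra $\O$ are classified by $H^0(V\otimes\O)$. A full
map $V'\to V$ has a projective module as its fiber, so $|V'|\to|V|$ is
smooth.

\begin{lem}\label{approx}
Let $\cD$ be a complex as above with $H^1(\cD)$ finitely generated. Let
$\O$ be a derived $R$-algebra and $\xi\in H^0(\cD\otimes\O)$. There is a
two-term finite free complex $V$ and a map $V\to\cD$, bijective on $H^1$,
for which $\xi$ lifts to $H^0(V\otimes\O)$. The image of $H^0(V)$ may be
taken to contain any given finite subset of $H^0(\cD)$.
\end{lem}

\begin{proof}
Take a presentation $V$ of $H^1(\cD)$ and lift it to a map $V\to\cD$. The
cone $\cD'$ has no cohomology above degree 0, and $H^0(\cD)\to H^0(\cD')$
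is onto. The image of $\xi$ in
$$H^0(\cD'\otimes\O)=H^0(\cD')\otimes\pi_0\O$$
is therefore a combination of finitely many elements of $H^0(\cD)$. Adjoin
these, and the given elements, as closed generators of $V^0$.
\end{proof}

\subsection{Charts}
Let $G^0,G^1$ be vector bundles on $X$, and put $\sB=\Hom(G^0,G^1)$. A
\emph{presentation} of a complex $I$ over $\Lambda_T$, or over $X\times S$,
is an exact triangle
$$K\xrightarrow{A}G\to I,\qquad G=\{G^0\xrightarrow{B}G^1\}.$$
Here $K$ is a vector bundle and $B$ is given by a map from the base to
$\sB$. We also require the surjectivity of the induced map of finite
modules on the base,
\begin{equation}\label{versal}
\sB\otimes\O\to\Hom(G^0,Q).
\end{equation}

Let $S$ be affine and smooth over $P\times X^r$. Presentations exist on
$X\times S$ by Serre vanishing. Take $m'\gg m\gg0$. Choose a map
$\O(-m)^a[-1]\to I$ which is onto on $h^1$, and then a map from
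$\O(-m')^b$ to its cone which is onto on $h^0$.

\begin{defn}
A chart for $S$ is built from the following data.
\begin{enumerate}
\item[(i)] The completion $W$ along a closed embedding of $S$ in an affine
variety which is smooth over $\sB\times X^r$, compatibly with the marked
points.
\item[(ii)] A finite projective $\Lambda_W$-module $K$. We put
$\cC=\Hom_{\Lambda_W}(K,G)$.
\item[(iii)] A two-term finite free $\O_W$-complex $V$ and a chain map
$e\colon V\to\cC$ which is bijective on $H^1$.
\item[(iv)] A lift $S\to|V|$.
\end{enumerate}
The chart $T$ is the completion of $|V|$ along $S$. The tautological point
of $V$ gives a map $A\colon K\to G$ over $\Lambda_T$. We require $A$ to be
a presentation of a local complex $I_T$.
\end{defn}

Note that $H^1(\cC)=\Hom(K,\operatorname{coker}B)$ is finite over $\O_W$
and commutes with base change.

\begin{prop}\label{chart}
The obstruction sheaf of a chart $T$ is $\Ext^2_{\Lambda_T}(I,I)$. The
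chart is a thickening of $S$. The open set $T^\circ$ is classical and
regular, of pure dimension $\operatorname{vd}(S)+\rk E_T$.
\end{prop}

\begin{proof}
The obstruction sheaf is the cokernel of the Jacobian matrix of the
equations $dv=0$. The derivatives along $V^0$ have cokernel $\Hom(K,Q_T)$.
Differentiate $e^1d=Be^0$ along a vector field $\partial$ of $W$, using a
connection on $K$. Where $dv=0$, we obtain
$$e^1\big((\partial d)v\big)\equiv(\partial B)A\pmod{\operatorname{Im}B}.$$
Since $W$ is smooth over $\sB$ and \eqref{versal} is onto, the obstruction
sheaf is
$$\Hom(K,Q_T)\big/\Hom(G^0,Q_T)\circ A\ =\ \Ext^2_{\Lambda_T}(I,I).$$
Up to sign, this isomorphism is induced by the Kodaira-Spencer map.

At a closed point of $S$, the map from the obstruction space of $S$ to that
of $T$ is therefore
$$\Ext^2(I,I)_0\to H^0(\mathcal Ext^2(I,I)).$$
By \cite[Lemma 1.15]{PT}, the complex $R\mathcal Hom(I,I)_0$ has cohomology
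only in degrees 1 and 2, supported on a curve. The local-to-global
spectral sequence shows that the map is onto. So $S\subset T$ is
quasi-smooth.

Finally, $d$ is surjective wherever $B$ is. Thus $T^\circ$ is regular and
has the virtual dimension of $T$.
\end{proof}

The \emph{main component} $T^{main}$ is the reduced closure of $T^\circ$.
It may be reducible or empty.

\subsection{Extensions}
\begin{lem}\label{lift}
Let $U\subset U'$ be a closed embedding of classical neighborhoods of the
same scheme, and let $I$ be a local complex on $U'$. Every presentation of
$I|_U$ extends to $U'$.
\end{lem}

\begin{proof}
Represent $I$ by projective modules $I^{-1}\to I^0\xrightarrow{\delta}I^1$,
and $G\to I|_U$ by a chain map $(\mu^0,\mu^1)$. Lift $\mu^1$ arbitrarily.
We must lift the solution $(B,\mu^0)$ of the linear equation
$\mu^1B-\delta\mu^0=0$. The left side defines a map
$$(\sB\otimes\O_{U'})\oplus\Hom(G^0,I^0)\to\Hom(G^0,I^1).$$
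It is onto by \eqref{versal} and Nakayama's Lemma, and its target is flat
over $\O_{U'}$. Its kernel thus commutes with base change, so the solution
lifts. The fiber of the lifted map $G\to I$ is a vector bundle because it
is one over $U$.
\end{proof}

\begin{lem}\label{embed}
Let $S$ be affine and smooth over $P$. Every neighborhood $U$ of $S$ with a
local complex embeds in a chart, compatibly with the local complexes. In
particular, charts exist.
\end{lem}

\begin{proof}
Lemma \ref{lift} gives a presentation on the truncation of $U$. Lift $B$ to
$U$. The obstructions to lifting $G\to I$ lie in
$\Ext^{1+j}(G,I\otimes\pi_j\O_U)$ for $j\ge1$. These groups vanish, since
$G^\vee\otimes I$ lies in degrees at most 1.

Embed $U$ in the completion $W$ of some $\sB\times\A^l$ along $S$, and lift
$K$ to $\Lambda_W$. Then $A$ is an element of $H^0(\cC\otimes\O_U)$. Lemma
\ref{approx} supplies $V$ and the map $U\to|V|$.
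\end{proof}

The next result shows that enlarging a chart produces no new limits of
points of $T^\circ$.

\begin{lem}\label{extend}
Let $T$ be a chart for $S$, and let $M\to S$ be a map. Let $U\subset U'$ be
a closed embedding of classical neighborhoods of $M$, and let
$f\colon U\to T$ extend $M\to S$. Suppose $f^*I_T$ extends to a local
complex on $U'$.

Then $f$ extends to a map $U'\to T$ under which $T^\circ$ has inverse image
$U'^\circ$. In particular,
$$f\big(U\cap\overline{U'^\circ}\big)\subset T^{main}.$$
\end{lem}

\begin{proof}
Extend the presentation to $U'$ by Lemma \ref{lift}. By smoothness,
$U\to W$ extends to a map $U'\to W$ over $\sB$. We may replace $W$ by a
completion of $W\times\A^l$ along $M$, and so assume that $U'\to W$ is a
closed embedding. Isomorphisms of projective modules lift, so the bundle
$K$ on $U'$ is restricted from $W$. The presentation is then an element
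$A\in H^0(\cC\otimes\O_{U'})$.

Put $\mathsf H=H^1(V)=H^1(\cC)$. Both $V$ and $\cC$ map to $\mathsf H[-1]$.
For each quotient $\O$ of $\O_W$, we have an exact sequence
$$H^0(V)\otimes\O\to H^0(V\otimes\O)\to
\operatorname{Tor}_1^{\O_W}(\mathsf H,\O)\to0.$$
Choose $v\in H^0(V\otimes\O_{U'})$ with the same image in
$\operatorname{Tor}_1$ as $A$. Over $U$, the difference between $v$ and the
point $f$ comes from $H^0(V)\otimes\O_U$. Lift the difference to
$H^0(V)\otimes\O_{U'}$ and subtract it. We obtain an extension of $f$.

The extension need not induce the given local complex, but it induces the
given $B$. Hence it induces $Q_{U'}=\operatorname{coker}B$.
\end{proof}

\subsection{The virtual class}
Let $S\to P$ be a Jouanolou cover and $i\colon S\to T$ a chart. Let $R$ be
the classical complete local ring of $T$ at a closed point, and let
$\Lambda$ be the corresponding ring of Section \ref{local}.

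\begin{lem}\label{support}
Over $R$, the local complex has the form $\{\Lambda\xrightarrow{s}F\}$,
with $(F,s)$ as in Lemma \ref{alg}. The subscheme $Y\subset\Spec R$
contains the completion of $T^{main}$. Hence
$S\cap T^{main}\subset S\times_PH$.
\end{lem}

\begin{proof}
Away from $\Supp Q$, the complex $I$ is $\{K\to\ker B\}$, and the maximal
minors define a map $I\to\det I\cong\Lambda$. The ring $\Lambda$ has depth
at least 3 along $\Supp Q$, and $I^\vee$ begins in degree $-1$. So the local
cohomology of $I^\vee$ vanishes below degree 2, and the map extends over
$\Supp Q$.

Over $S$, this map and the canonical one are both isomorphisms outside a
set of depth at least 2. They therefore agree up to a unit. The cone $F$ is
perfect, and its derived restriction to the closed fiber is a module. Thus
$F$ is a module, flat over $R$.

Over $T^\circ$, the section $s$ generates $F$, so $F$ is an algebra. The
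remaining claims follow since $Y$ is closed.
\end{proof}

\begin{thm}\label{class}
There is a class
$$[H_n(X,\beta)]^{vir}\in A_c(H_n(X,\beta),\Z)$$
whose pull-back to $S\times_PH$ is $i^![T^{main}]$ for every Jouanolou cover
$S$ and every chart $T$. On the open set of embedded curves, it agrees with
$[P_n(X,\beta)]^{vir}$.
\end{thm}

\begin{proof}
By Proposition \ref{chart} and Lemma \ref{support}, each choice of $S$ and
$T$ defines a class in $A_c(H)$.

Two charts for $S$ embed in a third, by Lemma \ref{embed} applied to their
pushout. So consider an embedding of charts $j\colon T\to T'$. Lemma
\ref{extend}, with $f$ the identity, shows that $T\cap T'^{main}$ is
contained in $T^{main}$. Hence $j^![T'^{main}]$ is a top dimensional cycle
on $T^{main}$. Its restriction to the dense open set $T^\circ$ is the
fundamental class, since $T^\circ$ and $T'^\circ$ are classical and regular.
Therefore
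$$j^![T'^{main}]=[T^{main}],$$
and the two charts define the same class.

Two Jouanolou covers are dominated by their fiber product. Given a smooth
map $S'\to S$ of affine schemes, embed $S'$ in $S\times\A^l$. The completion
of $T\times\A^l$ along $S'$ is a chart whose main component is the flat
pull-back of $T^{main}$. So the class is independent of $S$.

Finally, $[S]^{vir}=i^![T]^{vir}$, and $[T]^{vir}$ agrees with $[T^{main}]$
on $T^\circ$. This proves the last claim.
\end{proof}

\begin{thm}\label{defo}
Let $\mathcal X\to\Delta$ be a smooth projective family of 3-folds over a
nonsingular quasi-projective base. The relative Honsen space $\mathcal H$
carries a class of dimension $c+\dim\Delta$ whose Gysin restriction to each
$t\in\Delta$ is $[H_n(X_t,\beta)]^{vir}$.
\end{thm}

\begin{proof}
Repeat the construction with $\mathcal X\times_\Delta T$ in place of
$X\times T$. Now $\sB$ is a vector bundle over $\Delta$. The fiber $T_t$ of
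a relative chart is a chart for $S_t$.

Let $\widehat T$ be the classical completion of $T$ along $S_t$. Since $X_t$
is nonsingular, the projection from the formal spectrum of
$\pi_0\Lambda_{T_t}$ to $X_t$ extends to that of $\Lambda_{\widehat T}$. The
extension identifies $\Lambda_{\widehat T}$ with the completion of
$X_t\times\widehat T$, because both are flat over $\widehat T$ and they agree
over $T_t$.

So $\widehat T$ carries a local complex for the fixed 3-fold $X_t$. Lemma
\ref{extend} gives $T_t\cap T^{main}\subset T_t^{main}$. As in the previous
proof, $[T^{main}]$ then restricts to $[T_t^{main}]$.
\end{proof}

\subsection{Multiplicities}
\begin{thm}\label{mult}
Let $H'$ be an irreducible component of $H$ whose general domain curve is a
local complete intersection. Then $\dim H'\ge c$. If equality holds, the
coefficient of $H'$ in $[H]^{vir}$ is the length of the local ring of $H$
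along $H'$.
\end{thm}

\begin{proof}
Take $R$, $F$ and $Y$ as in Lemma \ref{support}, at a point over such a
curve. Over $Y$, each local factor of the algebra $F$ has the form
$$\O_Y[[z_1,z_2,z_3,y_1,\dots,y_e]]/(h_1,\dots,h_{e+2}).$$
Write $\O_Y$ as a quotient of a power series ring and lift the $h_j$. Add to
each $h_j$ a polynomial of degree 1 in $y$ whose coefficients are new
variables. We obtain a flat extension of $F$, and hence of the local
complex, over a regular complete local scheme $Y'\supset Y$.

The support of $Q$ consists of the points over which $\Spec F$ contains a
subscheme of length 2. Such subschemes, together with the point $z$, depend
on $3+2e$ parameters. Each imposes $2(e+2)$ independent linear conditions on
the new variables. For points in two different local factors, the numbers
are $3+e+e'$ and $e+e'+4$. Hence $Y'^\circ$ is dense in $Y'$.

By Lemma \ref{extend}, the inclusion $Y\to\Spec R$ extends to a map from $Y'$
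into the completion of $T^{main}$, which lies in $Y$. So $Y$ equals that
completion, and $Y$ is regular as it is a retract of $Y'$. Near the chosen
point, $S\times_PH$ is therefore the zero scheme of a section of $E_T$ on
the regular scheme $T^{main}$. Both claims follow from
\cite[Proposition 14.1]{Ful}.
\end{proof}

\section{Comparison with stable pairs}
Chow groups in this section have rational coefficients.

\subsection{Flags}
Let $\mathfrak F_k$ be the classical stack of length $k$ sheaves $\Theta$ on
$X$ with a complete flag. The graded pieces determine points
$x_1,\dots,x_k$. Put $\Theta^D=\Theta^\vee[3]$. We consider exact triangles
\begin{equation}\label{flag}
I'\to I\to\Theta[-1]
\end{equation}
in which $I$ and $I'$ have Tor-amplitude $[-1,1]$.

Given $I$ over a base $T$, such a triangle is determined by $\Theta$ and a
map $I\to\Theta[-1]$ which is onto on $h^1$. Let $\Fl_k(T)$ be the space of
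these data. Given instead $I'$ and the $x_i$, the triangle is determined by
$\Theta$ and a map $I'^\vee\to\Theta^D[-1]$ which is onto on $h^1$. Let
$\Fl'_k(T)$ be the space of those data.

Both spaces are open in total spaces of perfect complexes. Their truncations
are the flag Quot schemes of $h^1(I)$ and $h^1(I'^\vee)$, the latter with
prescribed supports. These are projective over $T$. When $T$ is a
neighborhood, we use the derived structure only on the formal completion
along $S$. Writing $Q'=h^1(I')$, we have
$$\Supp Q=\Supp Q'\cup\{x_1,\dots,x_k\}.$$
So $I$ and $(I',x_1,\dots,x_k)$ determine the same set $Z$ and the same ring
$\Lambda$.

The determinant of $\Theta$ is canonically trivial on
$X\times\mathfrak F_k$, since the stack is classical and the support has
relative codimension 3. At a closed point, \eqref{flag} comes from an exact
sequence $0\to F'\to F\to\Theta\to0$ in which the section of $F$ lies in
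$F'$. We thus have a single derived scheme
$$N_k=\Fl_k(P_n)=\Fl'_k(P_{n-k}\times X^k),$$
with projective maps $p\colon N_k\to P_n$ and $p'\colon N_k\to P_{n-k}$. It
is empty for large $k$.

\subsection{Points on nonsingular curves}
Consider a local complex $I'$ with marked points. Where $Q'=0$, let $C$ be
the scheme defined by the Fitting ideal of $h^1(I'^\vee)$. A point of the
base is \emph{good} if $Q'=0$ there and each $x_i$ is either off $C$ or a
nonsingular point of the curve $C$ in the fiber. This is an open condition.

On the good locus of a family \eqref{flag}, all the $x_i$ lie on $C$. Near
them, $I'$ is the ideal of $C$, and $L=h^1(I'^\vee)$ is the determinant of
the normal bundle of $C$. For the divisor $D=\sum x_i$, we have
$$\Theta^D=L|_D,\qquad I=\{\O\to\O_C(D)\}.$$
Let $L^{[k]}$ be the push-forward of $L|_D$ to the base.

\begin{lem}\label{split}
Let $T$ be a chart for a Jouanolou cover of $P_n$. The good locus of
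$\Fl_k(T)$ is Cohen-Macaulay of pure dimension $\operatorname{vd}(T)+k$.
There are classes $\alpha_k$ on $\Fl_k(T)$, supported on the closure of
$\{Q'=0\}$, such that
$$[T]^{vir}=[T^{main}]+\sum_{k\ge1}p_*\alpha_k$$
and $\alpha_k$ restricts to $c_k(L^{[k]})/k!$ on the good locus.
\end{lem}

\begin{proof}
Let $T^{(k)}\subset T$ be the set where $Q$ has length $k$ and, at each point
of its support, $I$ has the form
\begin{equation}\label{model}
\O\xrightarrow{(-v,u,0)^t}\O^3\xrightarrow{(u,v,g)}\O
\end{equation}
on the fiber, with $u=v=0$ a nonsingular curve. The good locus of $\Fl_k(T)$
is the inverse image of $T^{(k)}$.

In a deformation of \eqref{model} over a local base, the entries of the second
map still form a regular sequence with flat quotient. The first map is a
Koszul relation, so it is the cross product of the second map with a vector
$w$. On the fiber, $w$ equals $(0,0,1)$ modulo $(u,v,g)$. After a change of
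basis, $w=(0,0,1)$ and the deformation again has the form \eqref{model}.

Hence $T^{(k)}$ is open, and $I=\{\O\to\O_C(D)\}$ there for a relative divisor
$D$ of degree $k$ on a smooth family of curves. A flag is an ordering of $D$.
So the good locus is finite and flat of degree $k!$ over $T^{(k)}$.

By Proposition \ref{chart}, the obstruction sheaf on $T^{(k)}$ is
$$h^1(I^\vee)\otimes h^1(I)=L(-D)\otimes\O_D(D)=L|_D,$$
which is locally free of rank $k$ over the base. So the Jacobian matrix of
the equations of $T$ has locally free cokernel there. Eliminate a maximal set
of equations with independent differentials. The ideal of the remaining
equations is stable under all derivations, so it vanishes in characteristic
0. Thus $T^{(k)}$ is regular of dimension $\operatorname{vd}(T)+k$, and
$[T]^{vir}$ restricts to $c_k(L^{[k]})$ on it.

Represent $[T]^{vir}$ by a cycle. The terms meeting $T^\circ$ add up to
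$[T^{main}]$. Consider any other term $V$, and let $k\ge1$ be the length of
$Q$ at its generic point. If $V$ meets $T^{(k)}$, lift it by the closure of
its flat pull-back, divided by $k!$. Otherwise, take the closure of a closed
point in the generic fiber of $\Fl_k(T)|_V\to V$, divided by its degree. This
second kind of lift misses the good locus. In both cases, $Q'$ vanishes
generically on the lift. Let $\alpha_k$ be the sum of the lifts.
\end{proof}

\subsection{Marked charts}
Fix $k\ge1$ and put $P'=P_{n-k}$. Choose Jouanolou covers $S_0\to P'$ and
$\widetilde X\to X$. Let $S_r=S_0\times\widetilde X^r$.

\begin{lem}\label{marked}
There are charts $T_0$, $T_1$, $T^+$ for $S_0$, $S_1$, $S_k$ and flat,
formally smooth maps
$$\pi_0\colon T^+\to T_0,\qquad\pi_1,\dots,\pi_k\colon T^+\to T_1$$
extending the projections, with the following properties.
\begin{enumerate}
\item[(i)] Each map preserves $B$. For $i\ge1$, the map $\pi_i$ preserves
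the 1-jet of $A$ at $x_i$.
\item[(ii)] The points of $T_1^\circ$ which are not good have codimension at
least 4.
\item[(iii)] On the stratum of $(T^+)^\circ$ where the $x_i$ take $l$
distinct values, the condition that they all lie on $C$ has codimension $2l$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a presentation on $X\times S_0$ and an embedding
$S_0\subset\sB\times\A^m$. Let $W_r$ be the completion of
$\sB\times\A^m\times\widetilde X^r$ along $S_r$. Lifting $K$, we obtain
complexes $\cC_r$ with points $A\in H^0(\cC_r\otimes\O_{S_r})$.

Let $\overline\cC_0$ be the quotient of $\cC_0$ by $H^0(\cC_0)$. Let
$\overline\cC_1$ be the quotient of $\cC_1$ by the elements of $H^0(\cC_1)$
with zero 1-jet at the marked point. Both quotients have finitely generated
cohomology. By Lemma \ref{approx}, there are charts $T_r$ for $r=0,1$ with
$V_r\to\overline\cC_r$ full.

Let $\pi\colon W_k\to W_r$ be one of the $k+1$ projections. Let $\Lambda'$ be
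the completion of $X\times W_k$ along the inverse image of the set $Z$ of
$S_r$. The two lifts of $K$ become isomorphic over $\Lambda'$, and give a
complex $\cC'$ with maps
$$\cC_k\to\cC'\leftarrow\pi^*\cC_r.$$
Form the same quotient of each of these complexes, remembering only the marked
point $x$ retained by $\pi$. The cohomology of the quotients is killed by
$\operatorname{Fitt}_0(\operatorname{coker}B)\cdot\mathcal I_x^2$, where the
last factor is omitted if $r=0$. Modulo this ideal, the rings $\Lambda_{W_k}$,
$\Lambda'$ and $\pi^*\Lambda_{W_r}$ agree. Since $\Lambda'$ is flat over
$\Lambda_{W_k}$ and $\Lambda_{W_r}$, the three quotients are quasi-isomorphic.
We obtain a full map
$$\cC_k\to\pi^*\overline\cC_r$$
which respects the points $A$ and the 1-jets at $x$.

Let $\cD$ be the homotopy fiber product of $\cC_k$ and $\prod_\pi\pi^*V_r$
over $\prod_\pi\pi^*\overline\cC_r$. Its maps to $\cC_k$ and to each
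$\pi^*V_r$ are full. The given points combine to a point of $\cD$ over $S_k$.
Apply Lemma \ref{approx} to obtain $V^+\to\cD$. We may arrange that each
$V^+\to\pi^*V_r$ is full, and that $H^0(V^+)$ surjects onto
$H^0(\cC_k)$ modulo $\prod\mathcal I_{x_i}$. This defines $T^+$ and the maps
$\pi_i$, and proves (i).

Where $B$ is surjective, $|V_1|$ is a vector bundle which surjects onto the
1-jets at $x$ of maps $K\to\ker B$. These are matrices of size $(N+1)\times N$,
and $C$ is their degeneracy scheme. Corank at least 2 occurs in codimension 6.
Corank 1 occurs in codimension 2. There the point is good unless the
derivative
$$T_xX\to\Hom(\ker A(x),\operatorname{coker}A(x))\cong\C^2$$
fails to be onto, which imposes 2 more conditions. This proves (ii).
Similarly, $|V^+|$ surjects onto the values of $A$ at the $l$ distinct points,
which proves (iii).
\end{proof}

The maps $\pi_i$ are surjective on normal bundles, by smoothness. Moreover,
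$(T^+)^{main}$ is the flat pull-back of $T_0^{main}$. Its Gysin restriction to
$S_k$ is therefore the pull-back of $[H_{n-k}]^{vir}\times[X^k]$.

\subsection{Vanishing}
Let $\overline M$ be proper over $P'\times X^k$. Let $M$ be an affine scheme
which is an affine bundle over $\overline M\times_{P'\times X^k}S_k$. Let $U$
be a thickening of $M$ with a map to $T^+$ which extends $M\to S_k$ and is
surjective on normal bundles. An example is $U=T^+$. For $\alpha\in A_*(U)$,
define
$$\langle\alpha\rangle\in A_*(P')$$
by taking the Gysin restriction to $M$, descending to $\overline M$, and
pushing forward.

\begin{lem}\label{vanish}
Suppose $\alpha$ is supported over the points of $(T^+)^{main}$ which are not
good, and $\langle\alpha\rangle$ has dimension $c$. Then
$\langle\alpha\rangle=0$.
\end{lem}

\begin{proof}
Let $\Sigma_0=T_0^{main}\setminus T_0^\circ$. Let $\Sigma_1$ be the closure of
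the set in Lemma \ref{marked}(ii). By Lemma \ref{marked}(i), we may assume that
$\alpha=[V]$, where some $\pi_i$ maps $V$ into $\Sigma_r$ with $r=0$ or $1$. Put
$$E=E_{T_r},\qquad b=\rk E+\dim(S_r/P'\times X^r).$$
Then $\dim\Sigma_r\le c+b-1$ in both cases. The same bound holds for the
normal cone $\Gamma\subset E$ of $\Sigma_r\cap S_r$ in $\Sigma_r$.

The normal cone of $V\cap M$ in $V$ lies in the inverse image of $\Gamma$ under
$E_U\to E$. This inverse image is an affine bundle over
$\overline M\times_{P'\times X^r}\Gamma$. Descend the class of the cone along
the bundle and push it forward to $\Gamma$. The result lies in
$A_{c+b}(\Gamma)=0$. Its image under $0_E^!$ is the pull-back to $S_r$ of a
class on $P'\times X^r$ which pushes forward to $\langle\alpha\rangle$.
\end{proof}

The good locus $\mathcal G$ of $\Fl'_k(T^+)$ maps isomorphically to the
subscheme $\{x_1,\dots,x_k\in C\}$ of the good locus of $T^+$. This subscheme is
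locally defined by $2k$ equations. By Lemma \ref{marked}(iii), its stratum with
$l$ distinct points has codimension $3k-l$ in $T^+$. So $\mathcal G$ is a local
complete intersection of codimension $2k$.

Choose a class $\alpha'$ on the closure of $\mathcal G$ which restricts to
$c_k(L^{[k]})\cap[\mathcal G]/k!$. Let $\overline\alpha'$ be its push-forward to
$T^+$.

\begin{lem}\label{value}
$\displaystyle\langle\overline\alpha'\rangle=\binom{c-2(n-k)}{k}[H_{n-k}]^{vir}.$
\end{lem}

\begin{proof}
Let $\Delta_{ij}\subset\mathcal G$ be the Cartier divisor $\{x_i=x_j\}$. The flag
filters $L^{[k]}$ and gives
$$c_k(L^{[k]})=\prod_{i=1}^k\Big(c_1(x_i^*L)-\sum_{j<i}\Delta_{ij}\Big).$$
Let $\delta_{ij}$ be the pull-back of the diagonal class of $X\times X$, and put
$$\tau=\prod_{i=1}^k\Big(2\operatorname{ch}_3(x_i^*I')-\sum_{j<i}\delta_{ij}\Big).$$
Expand both products. A term is a forest on $\{1,\dots,k\}$ in which each vertex
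is either a root or has a smaller parent. Consider the subscheme of the good
locus of $T^+$ where points joined by an edge coincide and the roots lie on $C$.
By Lemma \ref{marked}(iii), these conditions meet properly. Riemann-Roch for a
regular embedding gives
$$2\operatorname{ch}_3(x_i^*I')=c_1(x_i^*L)\cap[\{x_i\in C\}].$$
So in both products, the term is the class of this subscheme capped with
$c_1(x_i^*L)$ for each root $i$, with the same sign.

Thus $\overline\alpha'$ and $\tau\cap[(T^+)^{main}]/k!$ agree on the good locus.
By excision and Lemma \ref{vanish}, $\langle\overline\alpha'\rangle$ is the
push-forward of
$$\frac{\tau}{k!}\cap\big([H_{n-k}]^{vir}\times[X^k]\big).$$
By Riemann-Roch on $X$, the number $d=\int_X2\operatorname{ch}_3(I')$ equals
$c-2(n-k)$. Integrating over $x_k,\dots,x_1$ in turn gives the factors
$d-k+1,\dots,d$.
\end{proof}

\subsection{The decomposition}
\begin{thm}\label{decomp}
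There are classes $\gamma_k\in A_c(N_k)_\Q$ such that
\begin{align*}
[P_n]^{vir}&=[H_n]^{vir}+\sum_{k\ge1}p_*\gamma_k&&\text{in }A_c(P_n)_\Q,\\
p'_*\gamma_k&=\binom{c-2(n-k)}{k}[H_{n-k}]^{vir}&&\text{in }A_c(P_{n-k})_\Q.
\end{align*}
\end{thm}

\begin{proof}
We first build a chart for $P_n$ which is compatible with the marked charts. For
each $k\ge1$, choose a Jouanolou cover $M_k$ of $\Fl'_k(S_k)$. Embed it in
$\Fl'_k(S_k)\times\A^l$, and let $U_k$ be the completion of
$\Fl'_k(T^+)\times\A^l$ along $M_k$. Then $U_k$ is a thickening to which Lemma
\ref{vanish} applies, with $\overline M=N_k$. It carries a triangle \eqref{flag},
and we have
\begin{equation}\label{same}
\langle\alpha'|_{U_k}\rangle=\langle\overline\alpha'\rangle.
\end{equation}

The affine scheme $M=\bigsqcup M_k$ lifts to any Jouanolou cover $S$ of $P_n$.
After multiplying $S$ by an affine space, we may assume that $M\subset S$ is
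closed. Apply Lemma \ref{embed} to $S\sqcup_M\bigsqcup U_k$ with the local complex
$I$. We obtain a chart $i\colon S\to T$ containing every $U_k$.

Take the classes $\alpha_k$ of Lemma \ref{split} for this chart. Let $\gamma_k$ be
the descent of $i^!\alpha_k$ from $\Fl_k(S)$ to $N_k$. Applying $i^!$ to Lemma
\ref{split} proves the first formula.

Let $U'_k$ be the completion of $\Fl_k(T)$ along $M_k$. It is a thickening,
because $M_k$ and $\Fl_k(S)$ are both smooth over $N_k$. The triangle on $U_k$
defines a closed embedding of thickenings
$$j\colon U_k\to U'_k$$
which identifies the two triangles. Functoriality of Gysin maps gives
$$p'_*\gamma_k=\big\langle j^!(\alpha_k|_{U'_k})\big\rangle.$$

Since $U_k'\to\Fl_k(T)$ is flat, $\alpha_k|_{U'_k}$ is supported on the closure of
$\{Q'=0\}$ in $U_k'$. Apply Lemma \ref{extend} to $U_k\to T^+$ and the local complex
$I'$ on $U'_k$. It shows that $j^!(\alpha_k|_{U'_k})$ is supported over
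$(T^+)^{main}$.

For $U=U_k$ or $U'_k$, the good locus has pure dimension
$$c+k+\dim(M_k/N_k)+\rk E_U.$$
This follows from the codimension of $\mathcal G$ in the first case and from Lemma
\ref{split} in the second. The good locus of $U'_k$ is Cohen-Macaulay. So $j$ is a
regular embedding of the expected codimension there, and $j^!$ preserves
fundamental classes.

Hence $j^!(\alpha_k|_{U'_k})$ and $\alpha'|_{U_k}$ both restrict to
$c_k(L^{[k]})/k!$ on the good locus of $U_k$. By excision, Lemma \ref{vanish}
applies to their difference. The second formula now follows from \eqref{same} and
Lemma \ref{value}.
\end{proof}

The primary fields $\tau_0(\eta)$ of \cite[Section 3.6]{PT} are defined by
$\operatorname{ch}_2$ of the universal sheaf. We restrict them to $H_n$ and put
$$H_{n,\beta}(\eta_1\cdots\eta_m)=\int_{[H_n(X,\beta)]^{vir}}\prod_i\tau_0(\eta_i).$$
For $\eta_i\in H^*(X,\Z)$, these are deformation invariant integers.

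\begin{cor}\label{series}
Formula \eqref{main} holds in $A_c(\operatorname{Chow}(X,\beta))_\Q(\!(q)\!)$. For
all primary insertions,
$$\sum_nP_{n,\beta}(\eta_1\cdots\eta_m)\,q^n
=\sum_nH_{n,\beta}(\eta_1\cdots\eta_m)\,q^n(1+q)^{c-2n}.$$
\end{cor}

\begin{proof}
The map $\rho$ is defined on seminormalizations, which have the same Chow groups.
On $N_k$, the sheaves $F$ and $F'$ have the same 1-cycle and the same
$\operatorname{ch}_2$. Apply Theorem \ref{decomp} and the binomial theorem.
\end{proof}

The relation is triangular with 1s on the diagonal, so each theory determines the
other.

\subsection{BPS counts}
Collect the insertions in exponential generating functions in variables $t$, as in
\cite[Section 3.6]{PT}. Define connected invariants by
$$\sum_{g,\beta}h_{g,\beta}(t)\,x^{1-g}v^\beta
=\log\Big(1+\sum_{n,\,\beta\ne0}H_{n,\beta}(t)\,x^nv^\beta\Big).$$

\begin{cor}
If $c>0$, or if $c=0$ and $\beta$ is primitive, the BPS state counts
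$n_{g,\beta}$ of \cite{PT} equal $h_{g,\beta}$. For irreducible $\beta$, they are
the virtual counts $H_{1-g,\beta}$ of Honsen curves of arithmetic genus $g$.
\end{cor}

\begin{proof}
Put $x=q/(1+q)^2$. Since $c$ is additive in $\beta$, Corollary \ref{series} shows
that the connected stable pairs series in class $\beta$ is
$$\sum_gh_{g,\beta}(t)\,q^{1-g}(1+q)^{2g-2+c}.$$
In the stated cases, this is the equation defining $n_{g,\beta}$ in
\cite[Sections 3.4 and 3.6]{PT}.
\end{proof}

For $-K_X$ nef, Pardon \cite{Par} proves
$(-q)^{-c/2}Z_{P,\beta}=(-iu)^cZ_{GW,\beta}$ with primary insertions, under
$-q=e^{iu}$. In that case, $\sum_nH_{n,\beta}\,x^n$ is therefore an algebraic
function of $x$, and
$$Z_{GW,\beta}=\Big(\frac{\sin(u/2)}{u/2}\Big)^c\sum_nH_{n,\beta}\,x^n,
\qquad x=\big(2\sin(u/2)\big)^{-2},$$
after analytic continuation in $q$.

\section{Examples}

\subsection{Local $\PP^1$}
Let $X$ be the projective completion of $\O_{\PP^1}(-1)^{\oplus2}$. For multiples
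of the zero section, the stable pairs series is $\prod_{m\ge1}(1-(-q)^mv)^m$; see
\cite{NN}. With $x=q/(1+q)^2$, it begins
$$1+xv-\frac{2x^3}{1-4x}\,v^2+\cdots.$$
In degree 1, the only Honsen curve is the zero section. In degree 2, a Honsen curve
is a ribbon with conormal bundle $\O(n-2)$ together with a nonzero map
$\O(1)^{\oplus2}\to\O(n-2)$. These are parameterized by $\PP^{2n-5}$ for $n\ge3$.
Corollary \ref{series} gives
$$H_{n,2[\PP^1]}=(-2)^{2n-5}.$$

The space $P_4(X,2[\PP^1])$ is shown in \cite[Section 4.1]{PT} to be $\PP^3$
thickened along a quadric, with invariant 4. Theorem \ref{decomp} splits this
number as
$$4=-8+\binom{-6}{1}\cdot(-2).$$
The second term comes from the quadric, where the pair is an embedded double line
with a point on it.

\subsection{A small tangent space}
\begin{prop}\label{nopot}
For suitable $n$ and $d$, the scheme $H_n(\PP^3,d)$ has a point with Zariski tangent
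space of dimension $4d-5$. It therefore admits no perfect obstruction theory of
virtual dimension $c=4d$.
\end{prop}

\begin{proof}
For a reduced curve singularity, let $\delta$ be the colength of its local ring in
the normalization. Let $m_1$ be the colength of its derivations in those of the
normalization. Stevens \cite[Example 1.9]{St} gives a union of 10 concurrent lines
in $\A^6$ with
$$\dim T^1=15,\qquad3\delta-m_1=20.$$

Pinch a nonsingular curve of genus $h\ge2$ at 10 points to obtain an integral curve
$C$ with this single singularity. Its arithmetic genus is $g=h+\delta$. The curve has
no vector fields, and its first order deformations have dimension
$$(3h-3+m_1)+15=3g-8.$$

Take a very ample line bundle of degree $d\gg0$, and let $f\colon C\to\PP^3$ be a
general projection. Then $f$ is a Honsen curve, and $H^1(f^*T_{\PP^3})=0$ by the
Euler sequence. The tangent space to $H_{1-g}(\PP^3,d)$ at $f$ has dimension
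$$(3g-8)+4d+3(1-g)=4d-5.$$
The virtual dimension of a perfect obstruction theory is at most the dimension of
any tangent space.
\end{proof}

\end{document}
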